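\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title[Positive solutions on coverings of intermediate growth]{On positive solutions of periodic elliptic operators on covering manifolds:\\ the case of intermediate growth}
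\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a normal covering of a closed Riemannian manifold. Lyons and Sullivan conjectured in 1984 that $M$ carries a nonconstant positive harmonic function if and only if its volume grows exponentially. Such functions are known to exist when the growth is exponential, and not to exist when it is polynomial.

We disprove the conjecture. We exhibit a group of growth at most $\exp(Cr^{0.77})$ such that, on every covering with this deck group, every nonnegative periodic elliptic operator has infinitely many linearly independent positive solutions. Moreover, although bounded harmonic functions on coverings of subexponential growth are constant, a nonconstant positive one may grow arbitrarily slowly along a sequence of radii. The solutions are modelled on the Li--Tam Green function of a \emph{critical} operator, whose pole is cancelled by the Green function of a \emph{subcritical} one.

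\medskip
\noindent 2020 \emph{Mathematics Subject Classification.} Primary 31C12; Secondary 35B09, 35J08, 20F69, 60J50.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_int}

Let $N$ be a closed connected Riemannian manifold of dimension at least two, and let $M\to N$ be a connected normal Riemannian covering with an infinite deck group $\Gamma$. We call $M$ a \emph{$\Gamma$-covering}. The volume of balls in $M$ has the same growth type as the number of elements in word balls of $\Gamma$. Consider on $N$ an elliptic operator
\begin{equation}\label{eq_P}
Pu:=-\diver\big(A\nabla u+u\tilde b\big)+b\cdot\nabla u+cu
\end{equation}
with smooth real coefficients, where $A$ is symmetric and positive definite. Its lift to any covering of $N$ is again denoted by $P$, and is called a \emph{periodic operator}. We write $\CC_P(M)$ for the cone of positive solutions of $Pu=0$ in $M$, and $P\geq0$ in $M$ if this cone is not empty.

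\begin{defi}
A manifold has the \emph{Liouville property} if its bounded harmonic functions are constant, and the \emph{strong Liouville property} if its positive harmonic functions are constant.
\end{defi}

On a nonparabolic manifold, the strong Liouville property says that the Martin boundary is a single point. This paper concerns the following proposed characterization of it, see \cite[p.~305]{LS} and the introduction of \cite{Po}.

\begin{conj}[Lyons--Sullivan]\label{conj_LS}
A $\Gamma$-covering carries a nonconstant positive harmonic function if and only if $\Gamma$ has exponential growth.
\end{conj}

Much is known in its favour. Margulis \cite{Ma} proved the strong Liouville property for symmetric random walks on nilpotent groups, and Lyons and Sullivan \cite{LS} proved it for virtually nilpotent coverings. By Gromov's theorem, this settles the case of polynomial growth. Lin and Pinchover \cite{LP} described $\CC_P(M)$ for all periodic operators on nilpotent coverings. Bougerol and \'Elie \cite{BoE} established the conjecture for discrete linear groups. Amir and Kozma \cite{AK} showed that every Cayley graph of exponential growth carries a nonconstant positive harmonic function, and Polymerakis \cite{Po} proved the same for coverings. Thus the ``if'' part is a theorem, and only groups of intermediate growth remain. For these, the theorems of Avez \cite{Av} and Kaimanovich \cite{Ka} give the Liouville property.

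We show that the ``only if'' part is false. It fails for a fixed deck group, for every metric on the base, and even for every nonnegative periodic operator (Theorem~\ref{thm_main}). We also show that boundedness in the Avez--Kaimanovich theorem cannot be replaced by any growth condition of $\liminf$ type, even for positive functions (Theorem~\ref{thm_slow}).

\medskip

Our starting point is the Green function of a critical operator, constructed by Li and Tam \cite{LT} for the Laplacian and by Ganguly and Pinchover \cite{GP} in general. On a parabolic manifold $Z$, the negative of this function is bounded below near infinity and is unbounded above. Only its pole keeps it from producing a positive harmonic function. Now take infinitely many copies of $Z$, and join them near the pole according to the pattern of the lattice $\Z^3$. The resulting ``comb'' is nonparabolic, so the pole can be cancelled by adding a \emph{positive} Green function. What is needed, then, is a comb that is covered by a $\Gamma$-covering of subexponential growth. The permutational wreath products of Bartholdi and Erschler \cite{BE} provide one.

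The ingredients have the following origins. The construction of positive solutions from ends is classical, see for example \cite{LT2}. The groups, and the control of their growth by inverted orbits, come from \cite{BE,BE2}. Potential kernels of recurrent graphs were used in \cite{BDKY,AK2} to build sign-changing harmonic functions on wreath products with finite lamp groups. Our contribution is the observation that a transient lamp group yields positive solutions while the growth remains subexponential, together with the treatment of general operators and the construction in Section~\ref{sec_slow}.

\medskip

The paper is organized as follows. The results are stated in Section~\ref{sec_res} and proved in Sections~\ref{sec_main} and~\ref{sec_slow}. Section~\ref{sec_LT} relates our harmonic functions to the Li--Tam Green function. Section~\ref{sec_ex} contains an explicit example on a Cayley graph and the questions that we leave open.

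\medskip

Finally, we fix some notation. The letter $C$ denotes positive constants that may change from line to line, and $z_0$ is a reference point of $M$. The word length of a group element $g$ is $|g|$. Deck groups act on the left, and permutation groups on the right. If a group with a finite generating set $S$ acts transitively on a set $X$, the \emph{Schreier graph} joins $x$ to $xs$ for all $s\in S$. The \emph{energy} $\EE(\phi)$ of a function on a graph is the sum of $(\phi(x)-\phi(y))^2$ over all edges $xy$.

\section{Statement of the main results}\label{sec_res}

We begin with the notions from criticality theory that we use; see \cite{GP,Pi}.

\begin{defi}
Suppose that $P$ has a positive supersolution on a connected noncompact manifold $Y$, and let $\{Y_j\}$ be an exhaustion of $Y$ by smooth relatively compact domains. Then the generalized maximum principle holds in each $Y_j$, and the Dirichlet Green functions $G_P^{Y_j}$ increase with $j$. We call $P$ \emph{subcritical} in $Y$ if their limit $G_P^Y$ is finite off the diagonal, and \emph{critical} otherwise. An \emph{end} of $Y$ is a domain with noncompact closure and with a nonempty, compact, smooth boundary.
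\end{defi}

Next we describe the groups. Grigorchuk's group $\GG$ \cite{Gr} acts on infinite binary sequences and is generated by the set of involutions $S=\{\mathsf a,\mathsf b,\mathsf c,\mathsf d\}$. Here $\mathsf a$ changes the first letter, and
\[
\mathsf b=(\mathsf a,\mathsf c),\qquad \mathsf c=(\mathsf a,\mathsf d),\qquad \mathsf d=(1,\mathsf b),
\]
where $(g_0,g_1)$ sends the sequence $i\xi$ to $i(\xi g_i)$. Let $Q$ be the stabilizer of the sequence $111\ldots$

For a subgroup $H\leq\GG$, let $X_H=H\backslash\GG$ be its Schreier graph, with root $o=H$. The \emph{inverted orbit growth} of $H$ is
\begin{equation}\label{eq_delta}
\delta_H(n):=\max\#\{og_0^{-1},\dots,og_n^{-1}\}=\max\#\{g_0H,\dots,g_nH\},
\end{equation}
where the maximum is over all sequences with $g_0=1$ and $g_{i-1}^{-1}g_i\in S\cup\{1\}$.

\begin{rem}\label{rem_G}
Put $\alpha=\log2/\log(2/\eta)=0.767\ldots$, where $\eta$ is the real root of $t^3+t^2+t-2$. We use the following known facts.
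\begin{enumerate}
\item[(G1)] The growth of $\GG$ is superpolynomial \cite{Gr}, and $\#\{g:|g|\leq n\}\leq\exp(Cn^\alpha)$ \cite{Ba}.
\item[(G2)] $\delta_Q(n)\leq Cn^\alpha$ for $n\geq1$ \cite[Section~4]{BE}.
\item[(G3)] $X_Q$ is the half-line $\{0,1,2,\dots\}$ with $o=0$. The generator $\mathsf a$ joins $2k$ to $2k+1$, exactly two of $\mathsf b,\mathsf c,\mathsf d$ join $2k+1$ to $2k+2$, and all other edges are loops. This is read off from the definition.
\item[(G4)] Let $\GG_m$ be the finite index subgroup that fixes the prefix $1^m$. For $g\in\GG_m$ define $g|_m$ by $(1^m\xi)g=1^m(\xi\, g|_m)$. Then $g\mapsto g|_m$ is a homomorphism of $\GG_m$ onto $\GG$. If $g\in Q$, then for all large $m$ the element $g|_m$ lies in the group $V=\{1,\mathsf b,\mathsf c,\mathsf d\}$. These are the self-replication and contraction properties of $\GG$, see \cite[Chapter~VIII]{dlH}.
\end{enumerate}
\end{rem}

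Let $\Lambda$ be the direct product of three infinite dihedral groups, and let $T$ be its standard generating set of six involutions. The Cayley graph of $\Lambda$ is the lattice $\Z^3$.

\begin{defi}\label{def_Gamma}
For $H\leq Q$, let $\Gamma_H$ be the group of permutations of $\YY_H:=X_H\times\Lambda$ generated by $S\cup T$, where $s\in S$ and $t\in T$ act by
\[
(x,\ell)s=(xs,\ell),\qquad
(x,\ell)t=\begin{cases}(x,\ell t)&\text{if }x=o,\\ (x,\ell)&\text{if }x\neq o.\end{cases}
\]
\end{defi}

This is the permutational wreath product $\Lambda\wr_{X_H}\GG$. Its Schreier graph $\YY_H$ is a comb: it consists of the lattice $\{o\}\times\Lambda$, with a copy of the infinite graph $X_H$ (a \emph{tooth}) attached at each vertex. We can now state our main result.

\begin{thm}\label{thm_main}
Let $M$ be any $\Gamma_Q$-covering of a closed Riemannian manifold. Then
\begin{enumerate}
\item $\vol B(z_0,r)\leq\exp(Cr^\alpha\log r)$ for all $r\geq2$.
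\item For every periodic operator $P$ of the form \eqref{eq_P} with $P\geq0$ in $M$, the cone $\CC_P(M)$ contains infinitely many linearly independent functions.
\item $M$ carries a nonconstant positive harmonic function $u$ satisfying $u(z)\leq1+d(z_0,z)$.
\end{enumerate}
\end{thm}

Every finitely generated group is a quotient of the fundamental group of a closed surface. Taking products with spheres, we obtain $\Gamma_Q$-coverings in all dimensions from two on.

\begin{cor}
Conjecture~\ref{conj_LS} is false in every dimension at least two.
\end{cor}

\begin{rem}
Part (2) requires no symmetry of $P$. It applies at the generalized principal eigenvalue, where on a nilpotent covering the positive solution is unique up to a constant factor \cite{LP}. The exponent $\alpha$ in part (1) is the exact volume exponent of $\GG$ itself \cite{EZ}.
\end{rem}

By \cite{Ka}, a nonconstant harmonic function on a covering of subexponential growth is unbounded. Our second theorem shows that no rate of growth can be guaranteed at all large radii.

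\begin{thm}\label{thm_slow}
Let $f:[1,\infty)\to(0,\infty)$ satisfy $f(r)\to\infty$ as $r\to\infty$. There is a subgroup $H\leq Q$ such that $\Gamma_H$ has subexponential growth, and every $\Gamma_H$-covering carries a nonconstant positive harmonic function $u$ with
\[
\liminf_{r\to\infty}\ \frac1{f(r)}\sup_{B(z_0,r)}u=0.
\]
\end{thm}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_main}

The proof rests on three lemmas. The first cancels a pole by means of the positive Green function.

\begin{lem}\label{lem_ends}
Let $P$ be subcritical in a manifold $Y$.
\begin{enumerate}
\item Every end $E$ carries a positive solution $w$ of $Pw=0$ that is smooth up to $\partial E$ and vanishes there. If $P=-\Delta$, then $w$ can be chosen so that
\begin{equation}\label{eq_trunc}
\int_E|\nabla\min\{w,t\}|^2\leq Ct\qquad\forall t>0.
\end{equation}
\item Let $E_1,\dots,E_m$ be disjoint ends. Let $w_i$ be a positive solution in $E_i$ that vanishes on $\partial E_i$, extended by zero to $Y$. Then there are linearly independent $u_1,\dots,u_m\in\CC_P(Y)$ with $u_i\geq w_i$. If $P=-\Delta$, then $u_i-w_i$ is bounded.
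\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $x_0\in E$, and take an exhaustion with $\partial E\cup\{x_0\}\subset Y_1$. Let $v_j$ solve $Pv_j=0$ in $E\cap Y_j$, with boundary values $0$ on $\partial E$ and $c_j$ on $E\cap\partial Y_j$. Choose the constant $c_j>0$ so that $v_j(x_0)=1$. The Harnack inequality bounds $v_j$ on compact subsets of $E$, and the generalized maximum principle then bounds it in a collar of $\partial E$. By elliptic regularity, a subsequence converges smoothly on compact subsets of $\overline E$ to the required $w$. If $P=-\Delta$, Green's formula gives
\[
\int_{E\cap Y_j}|\nabla\min\{v_j,t\}|^2
=\int_{E\cap Y_j}\nabla v_j\cdot\nabla\min\{v_j,t\}
=\min\{c_j,t\}\int_{\partial E}|\nabla v_j|\leq Ct,
\]
and \eqref{eq_trunc} follows by lower semicontinuity.

(2) Since $w_i$ vanishes on $\partial E_i$, integration by parts yields $Pw_i=-\mu_i$ in $Y$. Here $\mu_i$ is the measure on $\partial E_i$ with the smooth nonnegative density $A\nabla w_i\cdot\nu$, and $\nu$ is the unit normal pointing into $E_i$. Hence
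\[
u_i:=w_i+G_P^Y\mu_i\in\CC_P(Y).
\]
If $P=-\Delta$, the maximum principle gives $G_P^{Y_j}\mu_i\leq\max_{\partial E_i}G_P^Y\mu_i$, so $u_i-w_i$ is bounded.

Suppose that $\sum_k a_ku_k=0$, and put $\mu=\sum_k|a_k|\mu_k$. The ends are disjoint, so $|a_i|w_i\leq G_P^Y\mu$, and therefore $|a_i|u_i\leq2G_P^Y\mu$ in $Y$. For large $j$, the function $G_P^Y\mu-G_P^{Y_j}\mu$ is the solution in $Y_j$ with boundary values $G_P^Y\mu$. By the generalized maximum principle,
\[
|a_i|u_i\leq2\big(G_P^Y\mu-G_P^{Y_j}\mu\big)\qquad\text{in }Y_j.
\]
Letting $j\to\infty$, we get $a_i=0$.
\end{proof}

Let $\lambda_1$ be the principal eigenvalue of $P$ on the closed manifold $N$, and let $\Phi$ and $\Phi^\star$ be positive principal eigenfunctions of $P$ and of its formal adjoint. As in \cite{GP}, we use the modified ground state transform
\[
Lv:=\Phi^\star(P-\lambda_1)(\Phi v).
\]
Since $L1=L^\star1=0$, it has the form
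\begin{equation}\label{eq_L}
Lv=-\diver(\hat A\nabla v)+\hat b\cdot\nabla v,\qquad \hat A=\Phi\Phi^\star A,\qquad \diver\hat b=0.
\end{equation}
The next lemma transfers nonnegativity from $M$ to the base by the usual averaging with an invariant mean. It is not needed for the Laplacian.

\begin{lem}\label{lem_desc}
Let $\Gamma$ be amenable with $\operatorname{Hom}(\Gamma,\R)=0$. If $P\geq0$ in a $\Gamma$-covering $M$, then $\lambda_1\geq0$.
\end{lem}

\begin{proof}
Write a positive solution as $\Phi e^\psi$. Then
\[
L\psi=\hat A\nabla\psi\cdot\nabla\psi-\lambda_1\Phi\Phi^\star\geq-\lambda_1\Phi\Phi^\star.
\]
By periodicity, the Harnack inequality and interior estimates, $|\nabla\psi|$ is bounded. Let $\bar\psi(z)$ be the value of a right invariant mean on the bounded function $\gamma\mapsto\psi(\gamma z)-\psi(\gamma z_0)$. These functions of $z$ are uniformly Lipschitz. Hence $\bar\psi$ is Lipschitz, and the mean commutes with integration against test functions. Consequently, $L\bar\psi\geq-\lambda_1\Phi\Phi^\star$ in the sense of distributions.

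Invariance of the mean gives $\bar\psi(\sigma z)=\bar\psi(z)+\bar\psi(\sigma z_0)$ for $\sigma\in\Gamma$. So $\sigma\mapsto\bar\psi(\sigma z_0)$ is a homomorphism, which must vanish. Thus $\bar\psi$ descends to $N$. Integrating over $N$ and using $L^\star1=0$, we obtain $0\geq-\lambda_1\int_N\Phi\Phi^\star$.
\end{proof}

The third lemma is the counting argument of \cite{BE,BE2}, which we include in the form that we need.

\begin{lem}\label{lem_growth}
If $\delta_H(n)=o(n)$, then $\Gamma_H$ has subexponential growth. Moreover, for $n\geq2$ the group $\Gamma_Q$ has at most $\exp(Cn^\alpha\log n)$ elements of length at most $n$.
\end{lem}

\begin{proof}
Let $\gamma=\sigma_1\cdots\sigma_n$ with $\sigma_i\in S\cup T\cup\{1\}$. Let $g_i\in\GG$ be the product of those letters among $\sigma_1,\dots,\sigma_i$ that belong to $S$. When $\gamma$ is applied to $(x,\ell)$, a letter $\sigma_i\in T$ has an effect exactly when $xg_i=o$. Therefore,
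\[
(x,\ell)\gamma=(xg_n,\ell\varphi(x)),
\]
where $\varphi:X_H\to\Lambda$ is trivial outside $\{og_0^{-1},\dots,og_n^{-1}\}$, and $\sum_x|\varphi(x)|$ is at most the number of letters from $T$.

Put $k=\delta_H(n)$, and choose $i_1\leq\dots\leq i_k$ so that the points $og_{i_j}^{-1}$ exhaust this set. Then $\gamma$ is determined by the $k+1$ elements
\[
g_{i_1},\quad g_{i_1}^{-1}g_{i_2},\quad\dots,\quad g_{i_k}^{-1}g_n
\]
of $\GG$, and by the $k$ values of $\varphi$ at these points (we record the identity at a repeated point). The lengths of these $2k+1$ elements add up to at most $n$. Hence, for every $\varepsilon>0$, the number of such $\gamma$ is at most
\[
e^{\varepsilon n}\Big(\sum_{g\in\GG}e^{-\varepsilon|g|}\Big)^{k+1}\Big(\sum_{\ell\in\Lambda}e^{-\varepsilon|\ell|}\Big)^{k}.
\]
Both sums converge, since $\GG$ and $\Lambda$ have subexponential growth. If $k=o(n)$, the bound is $e^{\varepsilon n+o(n)}$, which proves the first assertion.

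For $H=Q$, by (G3) the support of $\varphi$ lies in $\{0,\dots,n\}$. So there are at most $\big((n+1)(2n+1)^3\big)^k$ choices of $\varphi$. The second assertion now follows from (G1) and (G2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Part (1) follows from Lemma~\ref{lem_growth}. For later use, we carry out the rest of the argument for any $H\leq Q$ with $\delta_H(n)=o(n)$. Write $\Gamma=\Gamma_H$ and $\YY=\YY_H$, and let $M$ be a $\Gamma$-covering.

\medskip

{\bf Step 1:} \emph{An intermediate covering.} Let $\Gamma_0$ be the stabilizer of $y_0=(o,1)\in\YY$, and set $Y=\Gamma_0\backslash M$. We identify the vertex $y_0\gamma$ with the image of $\gamma z_0$ in $Y$. In this way $\YY$ becomes a fibre of the covering $Y\to N$. The map $\gamma\mapsto\gamma z_0$ is an equivariant quasi-isometry from $\Gamma$ to $M$, so the inclusion $\YY\subset Y$ is a quasi-isometry. The comb has infinitely many infinite teeth. Therefore $Y$ has $m$ disjoint ends for every $m$, and they can be taken outside any given compact set.

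Fix a radius smaller than the injectivity radius of $N$, and let $B_y$ be the ball of this radius about $y\in\YY$. For a locally Lipschitz function $v$ on $Y$, let $\bar v(y)$ be its mean over $B_y$. Then
\begin{equation}\label{eq_disc}
\EE(\bar v)\leq C\int_Y|\nabla v|^2.
\end{equation}
Indeed, take a smooth bounded domain $U\subset M$ containing the corresponding balls about $\sigma z_0$ for all $\sigma\in S\cup T\cup\{1\}$. Apply the Poincar\'e inequality in $\gamma U$ to the lift of $v$, and sum over representatives $\gamma$ of $\Gamma_0\backslash\Gamma$. Since $U$ is covered by finitely many fundamental domains, we obtain \eqref{eq_disc}.

\medskip

{\bf Step 2:} \emph{Proof of part (2).} The group $\Gamma$ has subexponential growth, so it is amenable. It is generated by involutions, so $\operatorname{Hom}(\Gamma,\R)=0$. By Lemma~\ref{lem_desc} we have $\lambda_1\geq0$, and hence $\Phi$ is a positive supersolution in $Y$.

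We claim that $P$ is subcritical in $Y$. Take an exhaustion with $B_{y_0}\subset Y_1$, and let $v_j\geq0$ solve
\[
\Phi^\star P(\Phi v_j)=Lv_j+\lambda_1\Phi\Phi^\star v_j=\mathbf 1_{B_{y_0}}\ \text{ in }Y_j,\qquad v_j=0\ \text{ on }\partial Y_j.
\]
Extend $v_j$ by zero. When we multiply by $v_j$ and integrate, the drift term vanishes by \eqref{eq_L}, so
\[
\int_Y|\nabla v_j|^2\leq C\,\bar v_j(y_0).
\]
On the other hand, $\bar v_j$ has finite support and $y_0$ lies in the transient subgraph $\Z^3$ of $\YY$. Thus $\bar v_j(y_0)^2\leq C\EE(\bar v_j)$. Together with \eqref{eq_disc}, these inequalities show that $\bar v_j(y_0)$ is bounded. So $G_P^{Y_j}$ does not tend to infinity, and the claim is proved.

By Lemma~\ref{lem_ends}, $\CC_P(Y)$ contains $m$ linearly independent functions for every $m$. Lifting them to $M$ proves part (2).

\medskip

{\bf Step 3:} \emph{Proof of part (3).} For $g\in\GG$, define the effective resistance
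\[
R_H(g):=\sup\big\{(\phi(og)-\phi(o))^2\ :\ \phi:X_H\to\R,\ \EE(\phi)\leq1\big\}.
\]
We show that $M$ carries a nonconstant positive harmonic function $u$ with
\begin{equation}\label{eq_res}
\sup_{B(z_0,r)}u\leq C\Big(1+\max_{|g|\leq Cr}R_H(g)\Big)\qquad\forall r\geq1.
\end{equation}
The Cauchy--Schwarz inequality along a shortest path gives $R_H(g)\leq|g|$, so \eqref{eq_res} implies part (3) after rescaling $u$.

Apply Lemma~\ref{lem_ends} to $-\Delta$ and two disjoint ends that do not meet $B_{y_0}$. At least one of the two resulting harmonic functions is nonconstant. Call it $u$. Then $u\leq w+C$, where $w$ vanishes on $B_{y_0}$ and satisfies \eqref{eq_trunc}.

Effective resistances in $\Z^3$ are bounded. Passing from $y_0$ to $(o,\ell)$ in the lattice and then along the tooth, we see that every function $\phi$ on $\YY$ satisfies
\[
(\phi(y)-\phi(y_0))^2\leq C\big(1+R_H(g)\big)\EE(\phi),\qquad y=(og,\ell).
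\]
Take $\phi=\bar v$, where $v=\min\{w,t\}$ and $t=\inf_{B_y}w$. Then $\phi(y)=t$ and $\phi(y_0)=0$. By \eqref{eq_disc} and \eqref{eq_trunc}, we get $t^2\leq C(1+R_H(g))t$, and hence
\[
\inf_{B_y}u\leq C\big(1+R_H(g)\big).
\]
Now lift $u$ to $M$. Every $z\in B(z_0,r)$ lies within distance $\operatorname{diam}N$ of a point $\gamma z_0$ with $|\gamma|\leq Cr$, and $y_0\gamma=(og,\ell)$ for some $g$ with $|g|\leq|\gamma|$. The Harnack inequality, whose constant is uniform by periodicity, now yields \eqref{eq_res}.
\end{proof}

\section{Proof of Theorem~\ref{thm_slow}}\label{sec_slow}

In view of \eqref{eq_res}, we need a subgroup with sublinear inverted orbits whose resistance stays small over very long ranges. We build it by alternating between two kinds of subgroups. Finite index subgroups of $Q$ have sublinear inverted orbits. Subgroups of
\[
D_m:=\{g\in\GG_m:\ g|_m\in V\}
\]
have bounded resistance, as we show first.

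\begin{lem}\label{lem_bdd}
If $H\leq D_m$ for some $m$, then $\sup_{g\in\GG}R_H(g)<\infty$.
\end{lem}

\begin{proof}
Let $D'$ be the kernel of $g\mapsto g|_m$. By (G4), the group $\GG_m/D'\cong\GG$ acts freely on the graph $X_{D'}$ with finitely many orbits. So $X_{D'}$ is quasi-transitive, and by (G1) it has superpolynomial growth. By Varopoulos' theorem (see \cite[Chapter~I]{Wo}) such a graph is transient. By quasi-transitivity, the Green function of its simple random walk is bounded.

The Green function of a quotient Schreier graph is obtained by summing over fibres. The map $X_{D'}\to X_{D_m}$ is four-to-one, so the Green function of $X_{D_m}$ is bounded. Since $X_H$ covers $X_{D_m}$, its Green function is bounded as well. Consequently,
\begin{equation}\label{eq_unif}
\phi(x)^2\leq C\EE(\phi)\qquad\forall x\in X_H
\end{equation}
for all finitely supported $\phi$, and hence for all $\phi$ in their completion $\mathbf D_0$ with respect to $\EE$.

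We now use two classical facts about transient graphs \cite[Chapter~III]{So}. Every function of finite energy is the sum of an element of $\mathbf D_0$ and a harmonic function of finite energy. Moreover, if all bounded harmonic functions are constant, then so are all harmonic functions of finite energy. A bounded harmonic function on $X_H$ lifts to $\GG$, and is constant by (G1) and \cite{Av}. So every $\phi$ of finite energy is a constant plus an element of $\mathbf D_0$, and \eqref{eq_unif} gives $(\phi(og)-\phi(o))^2\leq4C\EE(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_slow}]
Say that two subgroups of $\GG$ \emph{agree up to $n$} if they have the same elements of length at most $n$. We use three elementary observations.
\begin{enumerate}
\item[(a)] If $H$ and $H'$ agree up to $n$, then $\delta_H(n)=\delta_{H'}(n)$, because $g_iH=g_jH$ means $g_i^{-1}g_j\in H$. Also, $\delta_H$ is subadditive, so $\delta_H(n)/n$ converges to its infimum.
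\item[(b)] If $H$ has finite index in $Q$, then $\delta_H(n)\leq[Q:H]\,\delta_Q(n)=o(n)$, by \eqref{eq_delta} and (G2).
\item[(c)] If $R_{H'}(g)<\rho$, then there is $n$ such that $R_H(g)<\rho$ whenever $H$ and $H'$ agree up to $n$. Indeed, the resistance is the decreasing limit of the resistances computed inside the balls about $o$. The labelled ball of radius $r$ is determined by the elements of the subgroup of length at most $2r+1$.
\end{enumerate}
Let $\St(l)$ be the finite index normal subgroup of $\GG$ that fixes all prefixes of length $l$. Since $V$ is finite,
\begin{equation}\label{eq_closed}
\bigcap_{l\geq1}D_m\St(l)=D_m.
\end{equation}

We construct finite index subgroups $Q=Q_1\geq Q_2\geq\cdots$ and integers $n_1<n_2<\cdots$ such that
\begin{equation}\label{eq_ind}
\delta_{Q_k}(n_k)\leq n_k/k.
\end{equation}
A suitable $n_1$ exists by (G2). Suppose that $Q_k$ and $n_k$ are given. By (G4), there is $m$ such that $H_k:=Q_k\cap D_m$ agrees with $Q_k$ up to $n_k$. By Lemma~\ref{lem_bdd}, the number $\rho_k:=1+\sup_gR_{H_k}(g)$ is finite. Choose $r_k\geq k$ with $f(r_k)\geq k\rho_k$. By (c), there is $n_k'>n_k$ such that every subgroup $H$ that agrees with $H_k$ up to $n_k'$ satisfies
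\begin{equation}\label{eq_rho}
R_H(g)<\rho_k\qquad\text{for all }|g|\leq kr_k.
\end{equation}
By \eqref{eq_closed}, for large $l$ the group $Q_{k+1}:=Q_k\cap D_m\St(l)$ agrees with $H_k$ up to $n_k'$. It has finite index in $Q$, so by (b) we can choose $n_{k+1}\geq n_k'$ satisfying \eqref{eq_ind}. This completes the induction.

Set $H=\bigcap_kQ_k$. Since $Q_{k+1}$ agrees with $Q_k$ up to $n_k$ for every $k$, so does $H$. By (a) and \eqref{eq_ind}, we have $\delta_H(n)=o(n)$. Thus $\Gamma_H$ has subexponential growth by Lemma~\ref{lem_growth}.

Furthermore, $H$ agrees with $Q_{k+1}$, and hence with $H_k$, up to $n_k'$. So \eqref{eq_rho} holds for all $k$. On any $\Gamma_H$-covering, the function $u$ in \eqref{eq_res} therefore satisfies, for all large $k$,
\[
\sup_{B(z_0,r_k)}u\leq C(1+\rho_k)\leq\frac{2C}{k}f(r_k).\qedhere
\]
\end{proof}

\section{Behaviour at infinity and the Li--Tam Green function}\label{sec_LT}

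We now make precise the picture described in the introduction. Let $M$ be a $\Gamma_Q$-covering, and let $Y$ be as in Section~\ref{sec_main}. The equivariant projection $\YY_Q\to X_Q$ defines a covering $\pi:Y\to Z$, where $Z$ is the covering of $N$ with fibre $X_Q$. By (G3), $Z$ is quasi-isometric to a half-line and has linear volume growth. So $-\Delta$ is critical in $Z$.

Let $G^Z$ be a Li--Tam Green function of $Z$ with a fixed pole. By \cite{LT} and \cite[Theorem~2.5]{GP}, it is bounded above outside a neighbourhood of the pole, and it is not bounded below.

\begin{prop}
Each tooth determines an end $E$ of $Y$ that $\pi$ maps isometrically onto a neighbourhood of infinity in $Z$. There is a positive harmonic function $u$ on $Y$ that is bounded on $Y\setminus E$ and satisfies
\[
u=-G^Z\circ\pi+O(1)\qquad\text{in }E.
\]
\end{prop}

\begin{proof}
Let $E'$ be the unbounded component of the complement of a large smooth compact domain in $Z$ containing the pole. The set $\pi^{-1}(E')$ is far from the lattice $\{o\}\times\Lambda$. Since $\YY_Q\subset Y$ is a quasi-isometry, the vertices in any component $E$ of this set belong to a single tooth. Hence the covering $E\to E'$ has degree one, and there is one such component for each tooth.

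For large $C$, the function $v=C-G^Z\circ\pi$ is positive, harmonic and unbounded in $E$. Let $h$ be the minimal positive harmonic function in $E$ that equals $v$ on $\partial E$. Then $h$ is bounded and $h\leq v$. So $w=v-h$ is positive in $E$ and vanishes on $\partial E$. Now apply part (2) of Lemma~\ref{lem_ends}.
\end{proof}

\section{Examples and concluding remarks}\label{sec_ex}

On the Cayley graph of $\Gamma_Q$, the counterexample is given by a formula.

\begin{example}
Define $\varrho$ on $X_Q=\{0,1,2,\dots\}$ by $\varrho(2k)=3k/2$ and $\varrho(2k+1)=1+3k/2$. Let $G_\Lambda$ be the positive Green function of the lattice. By (G3) and the definition of $G_\Lambda$,
\[
\sum_{s\in S}\big(\varrho(xs)-\varrho(x)\big)=\mathbf 1_{\{x=o\}},\qquad
\sum_{t\in T}\big(G_\Lambda(\ell t)-G_\Lambda(\ell)\big)=-\mathbf 1_{\{\ell=1\}}.
\]
Thus $-\varrho$ is a critical Green function and $G_\Lambda$ is a subcritical one. Put
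\[
h(x,\ell)=G_\Lambda(\ell)+\varrho(x)\mathbf 1_{\{\ell=1\}}.
\]
The generators in $T$ act only where $x=o$, and $\varrho(o)=0$. So the two poles cancel at $(o,1)$, and $h$ is harmonic on the comb. Hence $\gamma\mapsto h(y_0\gamma)$ is a nonconstant, positive, Lipschitz harmonic function for the simple random walk on $\Gamma_Q$. In particular, the converse of the theorem of Amir and Kozma \cite{AK} is false.
\end{example}

\begin{rem}
The proofs of subexponential growth and of part (2) of Theorem~\ref{thm_main} use only that $\Lambda$ is transient, has subexponential growth, and is generated by finitely many involutions. Taking $\Lambda=\GG$ gives a counterexample whose deck group is a torsion group.

Transience is essential to the argument. With two dihedral factors in place of three, the comb $\YY_Q$ is recurrent, and its positive harmonic functions are constant.
\end{rem}

\begin{rem}
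Harmonic functions lift to coverings, so the strong Liouville property fails whenever the deck group has $\Gamma_Q$ as a quotient. Taking direct products, we see that every finitely generated group of subexponential growth embeds in a counterexample to Conjecture~\ref{conj_LS}.
\end{rem}

Our results do not characterize the strong Liouville property, and they do not decide it for $\GG$ itself. We end with the two questions that they leave open.

\begin{prob}
If a $\Gamma$-covering has the strong Liouville property, must $\Gamma$ be virtually nilpotent?
\end{prob}

\begin{prob}
Does Theorem~\ref{thm_slow} remain true with $\limsup$ in place of $\liminf$?
\end{prob}

\end{document}
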